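\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Rep{\operatorname{Rep}}
\def\Per{\operatorname{Per}}
\def\Fib{\operatorname{Fib}}
\def\Ad{\operatorname{Ad}}
\def\Bun{\mathrm{Bun}}
\def\Div{\mathrm{Div}}
\def\Sat{\mathrm{Sat}}
\def\IC{\mathrm{IC}}
\def\Gr{\mathrm{Gr}}
\def\GL{\mathrm{GL}}
\def\hH{\widehat H}
\def\hT{\widehat T}
\def\hB{\widehat B}
\def\Gg{\mathscr G}
\def\Ff{\mathscr F}
\def\Ee{\mathscr E}
\def\Hh{\mathscr H}
\def\Ss{\mathscr S}
\def\Cc{\mathscr C}
\def\Zz{\mathscr Z}
\def\Aa{\mathfrak A}
\def\PP{\mathbf P}
\def\eps{\varepsilon}
\def\qlb{\overline{\mathbf Q}_\ell}
\def\flb{\overline{\mathbf F}_\ell}
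\def\dar{\dashrightarrow}

\title{Galois periods of reductive groups over local fields and the fibres of base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a separable quadratic extension of non-Archimedean local fields, and $H$ a connected reductive $F$-group. Prasad has conjectured that an irreducible representation of $H(E)$ which is distinguished by $H(F)$, relative to a certain quadratic character, is a base change from the opposite group $H^{\rm op}$. We prove this at the level of the semisimple parameters of Fargues and Scholze. There is no assumption on $H$, on $E/F$ or on the representation, and the coefficients may be $\ell$-adic or $\ell$-modular. In the $\ell$-adic case, we also make the excursion algebra of the Weil group of $F$ act on the space of invariant linear forms. This splits that space into summands indexed by the fibre of the base change map.
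\end{abstract}

\maketitle

\noindent 2020 Mathematics Subject Classification: 22E50, 11F70, 11S37

\noindent Keywords and Phrases: Base change, Distinguished representation, Galois involution, Hecke operator, Modular representation

\section{Introduction}

\subsection{}
Throughout, $E/F$ is a separable quadratic extension of non-Archimedean local fields, with residue characteristic $p$ and Galois group $\{1,\sigma\}$, and $H$ is a connected reductive group over $F$. Given a character $\chi$ of $H(F)$, a smooth representation $\pi$ of $H(E)$ is called \emph{$\chi$-distinguished} if $\Hom_{H(F)}(\pi,\chi)\neq0$, and \emph{distinguished} if this holds with $\chi=1$.

For $H=\GL_n$, a generic complex representation is distinguished exactly when its Langlands parameter is conjugate-orthogonal \cite{Fl,Ka,AKT,Ma}. When $H$ is a unitary group for $E/F$, distinction is governed by base change from $\GL_n(F)$, by work of Jacquet and of Feigon, Lapid and Offen \cite{FLO}.

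\subsection{}
Prasad \cite[\S13]{Pr} has proposed a common generalization. He defines a quasi-split $F$-group $H^{\rm op}$ and a quadratic character $\omega_H$ of $H(F)$, and predicts the following.
\begin{itemize}
\item[(A)] The parameter of an irreducible $\omega_H$-distinguished representation of $H(E)$ is the restriction to $E$ of a parameter of $H^{\rm op}$.
\item[(B)] The invariant linear forms, taken over the pure inner forms of $H$ which become trivial over $E$, are accounted for by the points in the fibre of this restriction map.
\end{itemize}
In his introduction he points out that no way is known of parametrizing linear forms by this fibre, and he asks for a geometric approach.

Beyond the two cases above, there are results for ${\rm SL}_n$ \cite{AP}, for ${\rm GSp}_4$ \cite{Lu}, for regular supercuspidal packets of depth zero \cite{Zh}, for the Steinberg representation \cite{BP} and for discrete packets of classical groups \cite{BPW}. For a general group, Takaya and Lin \cite{TL} obtain a version of (A), for parameters of Langlands--Shahidi type, as a prediction of their conjectural relative duality on the Fargues--Fontaine curve.

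\subsection{}
Fix a prime $\ell\neq p$. Fargues and Scholze \cite{FS} attach a semisimple parameter $\varphi_\pi$ of the Weil group $W_E$ to every irreducible smooth representation $\pi$ of $H(E)$ over $\qlb$ or $\flb$. Our first result is (A) for this parameter.

\begin{theo}[Theorem \ref{BC}]\label{T1}
Let $\pi$ be an irreducible $\omega_H$-distinguished representation of $H(E)$ over $\qlb$ or $\flb$. Then $\varphi_\pi$ is the restriction to $W_E$ of a semisimple parameter $W_F\to{}^LH^{\rm op}$.
\end{theo}

Here $F$ may have any characteristic, $p$ may be $2$, and $H$ and $E/F$ may be wildly ramified.

\subsection{}
Our second result gives the parametrization asked for in (B). We state it for the trivial character. The group ${}^LH^{\rm op}$ is then replaced by an explicit twist $\Gg_e$, defined in \S\ref{groups}. Put
\[
\Per(\pi)=\bigoplus_\alpha\Hom_{H_\alpha(F)}(\pi,1),
\]
where $\alpha$ runs over the kernel of $H^1(F,H)\to H^1(E,H)$ and $H_\alpha$ is the corresponding form of $H$. Let $\Fib(\varphi)$ be the finite set of conjugacy classes of semisimple parameters $\psi:W_F\to\Gg_e(\qlb)$ whose restriction to $W_E$ is conjugate to $\varphi$. A Galois-fixed element $\zeta$ of the centre of the dual group acts on $\Fib(\varphi)$ by twisting, and it pairs with each $\alpha$ by the Kottwitz map.

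\begin{theo}[Theorem \ref{DEC}]\label{T2}
Let $\pi$ be a smooth $\qlb$-representation of $H(E)$.
\begin{enumerate}
\item The excursion algebra of $(W_F,\Gg_e)$ acts on $\Per(\pi)$, functorially in $\pi$. This extends the action of the excursion algebra of $W_E$ through the Bernstein centre.
\item If $\pi$ is irreducible, this action gives a decomposition into generalized eigenspaces
\[
\Per(\pi)=\bigoplus_{\psi\in\Fib(\varphi_\pi)}\Per(\pi,\psi).
\]
\item The automorphism of $\Per(\pi)$ which multiplies the summand of index $\alpha$ by $\langle\alpha,\zeta\rangle$ carries $\Per(\pi,\psi)$ onto $\Per(\pi,\zeta\psi)$.
\end{enumerate}
\end{theo}

The last assertion gives relations between the multiplicities for the various $H_\alpha$ (Corollary \ref{inner}).

\subsection{}
There is a parallel with S\'echerre's treatment of supercuspidal representations of $\GL_n(E)$ for $p\neq2$ \cite{Se}. Its central step \cite[\S6]{Se} starts from a $\sigma$-selfdual type on a subgroup $J$ of $G=\GL_n(E)$. It uses the map $g\mapsto\sigma(g)g^{-1}$ to turn $(J,G^\sigma)$-double cosets into $(J,J)$-double cosets, so that distinction becomes a question about intertwining and selfduality. (The use of this map goes back to Gow \cite{Go} and Flicker \cite{Fl}.)

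A similar step appears here for the loop group, with the positive loop group in place of $J$ and the Satake sheaves in place of the type. The cohomological obstruction which forces $p\neq2$ in \cite{Se} then vanishes, and the two spaces of double cosets become isomorphic (Section \ref{DC}). Consequently, once periods are taken, a Hecke operator at a point $y$ agrees with the reversed operator at $\sigma y$. We use this to extend the action of $W_E$ on Hecke operators to $W_F$ (Section \ref{UP}).

Two more devices have analogues in \cite{Se}. The selfduality leaves a quadratic ambiguity, which we remove by testing on an auxiliary distinguished representation, as in \cite[Proposition 9.4]{Se}. The modular case is reduced to characteristic zero through the integral permutation module, as in \cite[Lemma 2.19]{Se}.

\subsection{}
Excursion operators are due to V.~Lafforgue \cite{La}. Assembling them into a parameter with values in an algebra is an idea of Drinfeld, developed in \cite{LZ}. That the dual group of a spherical variety can be read from the action of the Satake category is due to Gaitsgory and Nadler \cite{GN}; see also \cite{BZSV}. Section \ref{SD} is a variant of \cite[Proposition VI.12.1]{FS}.

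\subsection{}
We do not prove the whole of Prasad's conjecture. The parameter $\varphi_\pi$ does not record a monodromy operator, so our results say nothing about that operator. We do not prove the converse of (A), and we do not compute the dimension of $\Per(\pi,\psi)$.

\section{Notation and basic definitions}

\subsection{Twisted $L$-groups}\label{groups}
Let $q$ be the cardinality of the residue field of $F$. Put $\Lambda=\qlb$, fix $\sqrt q\in\Lambda$ and let $O=\mathbf Z_\ell[\sqrt q]\subseteq\Lambda$. Over $E$ we use the square root $(\sqrt q)^{f(E/F)}$. The letter $R$ stands for $\Lambda$ or $\flb$. For $w\in W_F$, put $\eps(w)=0$ if $w\in W_E$ and $\eps(w)=1$ otherwise. Fix $j\in W_F$ with $\eps(j)=1$.

Let $Q$ be the Galois group of a finite Galois extension of $F$ which contains $E$ and splits $H$. Let $\hH$ be the pinned dual group over $O$, with Borel pair $(\hB,\hT)$, and let $Z$ be the centre of $\hH(\Lambda)$. The Chevalley involution $\iota$ is the pinned automorphism of $\hH$ acting on weights by $\lambda\mapsto\lambda^\iota=-w_0\lambda$. It commutes with $Q$ and inverts $Z$. Let $2\rho$ be the sum of the positive coroots of $\hH$, and put $e=2\rho(-1)\in Z^Q$.

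Let $z\in Z^Q$ satisfy $z^2=1$, so that $z\in\hT(O)$. Define $\Gg_z$ to be $\hH\times Q$ with the group law
\begin{equation}\label{law}
(h,\gamma)(h',\gamma')=\bigl(z^{\eps(\gamma)\eps(\gamma')}\,h\cdot\iota^{\eps(\gamma)}\gamma(h'),\ \gamma\gamma'\bigr).
\end{equation}
The group $\Gg_1$ is ${}^LH^{\rm op}$, by definition of $H^{\rm op}$. For every $z$, the subgroup on which $\eps=0$ is the $L$-group of $H_E$.

Homomorphisms from Weil groups to these groups are always assumed to lie over $Q$. They are called \emph{semisimple} if their image is completely reducible. To extend a parameter $\varphi$ of $W_E$ to a homomorphism $W_F\to\Gg_z(R)$ is to give an element $x=(h,j)$ such that
\begin{equation}\label{ext}
x\varphi(w)x^{-1}=\varphi(jwj^{-1})\quad(w\in W_E),\qquad x^2=\varphi(j^2).
\end{equation}
The extension is continuous, since $W_E$ is open. The twist of $\psi$ by $\zeta\in Z^Q$ is $\zeta\psi:w\mapsto\zeta^{\eps(w)}\psi(w)$. Twisting by $\zeta^2$ is conjugation by $\zeta$, so $\zeta$ and $\zeta^{-1}$ act in the same way on conjugacy classes.

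\subsection{Excursion algebras}
Let $W$ be $W_E$ or $W_F$, regarded as an abstract group. For $\underline\gamma\in W^n$, let $\Gg_{\underline\gamma}$ be the component of $\Gg_z^n$ over the image of $\underline\gamma$ in $Q^n$. The excursion algebra is the colimit of the rings $O[\Gg_{\underline\gamma}]^{\hH}$ over all homomorphisms $\underline\gamma$ from free groups of finite rank to $W$. We denote it by $\Aa_E$ or $\Aa_F^z$. There is a natural map $\Aa_E\to\Aa_F^z$.

For a commutative $O$-algebra $B$, a homomorphism $W\to\Gg_z(B)$ gives a map from the excursion algebra to $B$, by evaluation. For $B=R$, this is a bijection between $\hH(R)$-conjugacy classes of semisimple homomorphisms and $R$-valued characters (\cite[\S11]{La}, \cite[Theorem 1]{Qu}).

\begin{lemm}\label{finite}
The ring $\Aa_F^z$ is integral over the image of $\Aa_E$. Let $\varphi$ be a semisimple parameter of $W_E$ over $R$. The characters of $\Aa_F^z$ extending the character of $\varphi$ correspond to the classes of semisimple $\psi:W_F\to\Gg_z(R)$ whose restriction is conjugate to $\varphi$. If $R=\Lambda$, they are finite in number.
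\end{lemm}

\begin{proof}
By \cite[Theorem 1.1]{Co}, if $\Gamma'$ has finite index in a finitely generated group $\Gamma$, the restriction map $\Hom(\Gamma,\Gg_z)/\!/\Gg_z\to\Hom(\Gamma',\Gg_z)/\!/\Gg_z$ is a finite morphism of $O$-schemes. Apply this to a free group $\Gamma$ mapping to $W_F$ and to the preimage $\Gamma'$ of $W_E$, which is free of finite rank. Since $\hH$-invariants are integral over $\Gg_z$-invariants, the first assertion follows.

The second holds because a normal subgroup of a completely reducible group is completely reducible \cite[Theorem 3.10 and \S6]{BMR}.

For the third, let $S_\varphi$ be the centralizer of $\varphi$ in $\hH(\Lambda)$, and let $x$ satisfy \eqref{ext}. Then $x$ acts on $S_\varphi$ by an involution, and the classes of extensions are indexed by $H^1(\mathbf Z/2,S_\varphi)$. This set is finite, since a linear algebraic group over $\Lambda$ has finitely many conjugacy classes of elements of order $2$.
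\end{proof}

\section{Preliminaries on Hecke operators}

We state the results of \cite{FS} that we use. All stacks are small v-stacks over $\overline{\mathbf F}_q$.

\subsection{Sheaves and curves}
Write $D(Y)$ for the derived category of solid $\Lambda$-sheaves on $Y$. For every map $g$, the functor $g^*$ has a left adjoint $g_\natural$, which satisfies base change and the projection formula \cite[VII.3.1]{FS}. Let $\Omega$ be the diamond attached to the completed algebraic closure of $F$. Pullback $D(Y)\to D(Y\times\Omega)$ is fully faithful \cite[VII.2.6]{FS}.

Let $X_S$ be the Fargues--Fontaine curve of $F$ over $S$. The curve of $E$ is its \'etale double cover $X_S'=X_S\times_FE$. Let $\Div$ and $\Div'$ be the spaces of degree one divisors on these curves. Then $\Div'\to\Div$ is a double cover with involution $\sigma$ (see \cite[\S IX.6]{FS}). The map $\Omega\to\Div$ is a $W_F$-torsor. It factors through a $W_E$-torsor $y_0:\Omega\to\Div'$, and
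\begin{equation}\label{y0}
y_0\circ w=\sigma^{\eps(w)}y_0\qquad(w\in W_F).
\end{equation}
Let $\Bun$ and $\Bun'$ be the stacks of $H$-bundles on $X_S$ and $X'_S$, and let $f:\Bun\to\Bun'$ be the pullback map.

\subsection{The Satake category}\label{satake}
For this paragraph see \cite[\S\S VI.9--11, VII.4--5, IX.2]{FS}. For a finite set $I$, let $\Hh^I\to\Div^I$ be the local Hecke stack of $H$. It classifies modifications $\Ff_0\dar\Ff_1$ of bundles on the completion of the curve along the given divisors, which are called the \emph{legs}.

Let $\Sat^I$ be the category of flat, perverse, universally locally acyclic $O$-sheaves on $\Hh^I$. It is stable under relative Verdier duality $\mathbb D$. The solid dual $K\mapsto K^\vee$ is a fully faithful contravariant functor on such sheaves, compatible with pullbacks and exterior products. Hecke operators are defined by the solid sheaves $\mathbb D(K)^\vee$, which we call \emph{kernels}. Thus the kernels are exactly the $K^\vee$ with $K\in\Sat^I$. The constructions below are made over $O$ and extended to $\Lambda$ by linearity and passage to direct summands.

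Let $A$, $A'$ be kernels with one leg. On the stack of chains $\Ff_0\dar\Ff_1\dar\Ff_2$, with one leg for each arrow, write $A_{ab}$ for the pullback of $A$ by the modification $\Ff_a\dar\Ff_b$. The $\natural$-pushforward of $A_{12}\otimes A'_{01}$ under the map forgetting $\Ff_1$ is a kernel $A\circledast A'$ with two legs. On the diagonal it is the convolution $A*A'$. Off the diagonal it is $A\boxtimes A'$.

Restriction to the locus of distinct legs is fully faithful on kernels \cite[VI.9.3]{FS}. The flip of the exterior product therefore extends to an isomorphism
\[
\kappa:A\circledast A'\simeq A'\circledast A,
\]
in which each kernel keeps its own leg. The commutativity constraint of $*$ is the restriction of $\kappa$ to the diagonal, multiplied by $-1$ when $A$ and $A'$ are both odd. Here the parity of the stratum indexed by $\lambda$ is that of $d_\lambda=\langle2\rho,\lambda\rangle$.

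Over $\Omega$, the kernels with one leg form a tensor category equivalent to $\Rep(\hH)$. The fibre functor $V$ is given by $V(K^\vee)=H^*(\Gr,K)^*$, where $\Gr$ is the affine Grassmannian \cite[VI.9.5, VI.11.1]{FS}. If $A$ is defined over $\Div$, then $W_F$ acts on $V(A)$; we call this the \emph{geometric} action. Multiplying it by $2\rho(|w|^{1/2})^{\pm1}$, for a fixed sign, gives the \emph{pinned} action, which makes $V(A)$ a representation of $\hH\rtimes W_F$. Let $\Ss$ be the category of kernels over $\Div$ for which this representation factors through $\hH\rtimes Q$. Then $V$ identifies $\Ss$ with $\Rep(\hH\rtimes Q)$.

All of this is compatible with finite separable extensions of $F$. In particular, the pullbacks to $\Div'$ of the objects of $\Ss$ are the corresponding kernels for $H_E$.

\subsection{Hecke operators}\label{hecke}
Let $y:S\to\Div'$ be a map, and let $A$ be a kernel. On the stack of modifications $\Ee_0\dar\Ee_1$ at $y$ of bundles on $X'_S$, we have two projections $p_0,p_1$ to $\Bun'\times S$. Put
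\[
T_{A,y}(M)=p_{1\natural}(A_{01}\otimes p_0^*M),\qquad M\in D(\Bun'\times S).
\]
This commutes with base change in $S$, and $T_{A,y}T_{A',y}=T_{A*A',y}$. The isomorphism $\kappa$ for $H_E$ gives $\kappa:T_{A,y}T_{A',y'}\simeq T_{A',y'}T_{A,y}$ for all $y,y'$. When $y$ and $y'$ are disjoint, this is the evident exchange of two independent modifications.

Let $\Cc=D_{\rm lis}(\Bun',\Lambda)$, viewed inside $D(\Bun'\times\Omega)$. The functors $T_A=T_{A,y_0}$ preserve $\Cc$ and define an action of $\Rep(\hH)$ on it \cite[IX.2.1]{FS}. We also write $T_{V(A)}$ for $T_A$.

Let $A\in\Ss$. By \eqref{y0}, the functor $T'_A=T_{A,\sigma y_0}$ also preserves $\Cc$. By descent, $W_F$ acts on $T_A\oplus T'_A$, and elements outside $W_E$ exchange the two summands. The action of $W_E$ on $T_A$ is the one used in \cite{FS}. The group $W_F\times W_F$ acts on $(T_A\oplus T'_A)(T_{A'}\oplus T'_{A'})$, one factor on each functor. We record two properties.
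\begin{itemize}
\item[(H1)] On $T_{A*A'}=T_AT_{A'}$, the element $w$ acts as $(w,w)$.
\item[(H2)] We have $\kappa\circ(w,w')=(w',w)\circ\kappa$.
\end{itemize}
The first holds because convolution is defined over $\Div'$. The second holds because $\kappa$ is defined over $\Div'\times\Div'$. Indeed, by full faithfulness, its pullbacks to $\Omega\times\Omega$ come from morphisms of $\Cc$, and these can be computed on the diagonal copy of $\Omega$.

\subsection{Parameters}\label{param}
Take representations $V_0,\dots,V_n$ of $\hH\rtimes Q$, an $\hH$-invariant vector $v\in V_0\otimes\dots\otimes V_n$, an $\hH$-invariant linear form $v'$ on this space, and $\underline\gamma\in W_E^n$. By complete reducibility, the functions
\begin{equation}\label{fun}
(g_1,\dots,g_n)\mapsto v'\bigl((1\otimes g_1\otimes\dots\otimes g_n)v\bigr)
\end{equation}
span $\Lambda[\Gg_{\underline\gamma}]^{\hH}$. There is a homomorphism $\Aa_E\otimes\Lambda\to\End({\rm id}_\Cc)$ sending \eqref{fun} to
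\begin{equation}\label{exc}
{\rm id}\xrightarrow{v}T_{V_0}\cdots T_{V_n}\xrightarrow{(1,\gamma_1,\dots,\gamma_n)}T_{V_0}\cdots T_{V_n}\xrightarrow{v'}{\rm id}
\end{equation}
\cite[VIII.4.1]{FS}. The trivial bundles form an open substack $i:[*/H(E)]\to\Bun'$, and $i_\natural$ embeds the smooth representations of $H(E)$ in $\Cc$ \cite[III.2.4, VII.7.1]{FS}. Thus $\Aa_E$ maps to the Bernstein centre.

This map is defined over $O$ and is compatible with change of coefficients. For an irreducible $R$-representation $\pi$, the resulting character of $\Aa_E$ defines $\varphi_\pi$. The map $\pi\mapsto\varphi_\pi$ is the usual one for tori. It is compatible with twisting, with normalized parabolic induction, and with homomorphisms inducing an isomorphism of adjoint groups \cite[\S\S IX.4--7]{FS}.

\section{Selfduality of the Satake category}\label{SD}

Let $s$ be the involution of $\Hh^I$ exchanging $\Ff_0$ and $\Ff_1$. Write $A^s=s^*A$. This operation preserves $\Sat^I$ \cite[\S VI.12]{FS}, hence it preserves kernels. It also preserves parity.

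Since $s^*$ commutes with exterior products, there is a unique isomorphism
\[
\tau:(A\circledast A')^s\simeq A^s\circledast A'^s
\]
which is the obvious one off the diagonal. By uniqueness, $\tau$ is compatible with associativity, with $\kappa$ and with $s^2=1$. Thus $s$ is a symmetric tensor involution, commuting with $W_F$. The same construction applies to $\Sat^I$, compatibly with $K\mapsto K^\vee$.

Reversing chains gives another isomorphism $r:(A\circledast A')^s\simeq A'^s\circledast A^s$. Comparison off the diagonal shows that
\begin{equation}\label{tau}
\tau=\kappa\circ r.
\end{equation}

\begin{prop}\label{selfdual}
The category $\Ss$ is stable under $s$. There are a tensor isomorphism $c_A:V(A)\to V(A^s)$ on the category of kernels over $\Omega$, and an element $z\in Z^Q$ with $z^2=1$, such that:
\begin{enumerate}
\item for $A\in\Ss$ and $(h,\gamma)\in\hH\rtimes Q$, we have $c_A\circ(h,\gamma)=(\iota(h),\gamma)\circ c_A$;
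\item $c_{A^s}\circ c_A$ is the action of $z$.
\end{enumerate}
The element $z$ is the same for $H$ and for the split form of $H$.
\end{prop}

\begin{proof}
We first find a tensor isomorphism commuting with the geometric action of $W_F$. By taking inverse transposes, it is enough to do this for perverse sheaves and the fibre functor $H^*(\Gr,-)$.

For a dominant weight $\lambda$, let $\IC_\lambda$ be the simple perverse sheaf extending $\Lambda[d_\lambda]$ from the stratum $\lambda$. The open strata provide canonical isomorphisms $\IC_\lambda^s\simeq\IC_{\lambda^\iota}$ and $w(\IC_\lambda)\simeq\IC_{w\lambda}$. Let $v_\lambda\in H^{-d_\lambda}(\Gr,\IC_\lambda)$ be the class equal to $1$ on the open stratum. It is a lowest weight vector, and $W_F$ permutes the $v_\lambda$.

Consider the locus where the relative position is exactly $(\lambda,\mu)$, or $\lambda+\mu$ when the two legs meet. There the fusion product of $\IC_\lambda$ and $\IC_\mu$ is $\Lambda[d_\lambda]\otimes\Lambda[d_\mu]$. This normalizes a projection $\IC_\lambda*\IC_\mu\to\IC_{\lambda+\mu}$. These projections are compatible with $s$, since the normalization can be read off the diagonal. They send $v_\lambda\otimes v_\mu$ to $v_{\lambda+\mu}$, up to a sign depending only on $d_\lambda$ and $d_\mu$.

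Any two fibre functors over $\Lambda$ are isomorphic. Choose a tensor isomorphism $c:H^*(\Gr,K)\to H^*(\Gr,K^s)$ such that the induced automorphism of the Tannakian group preserves the Borel pair. Then $c(v_\lambda)=t(\lambda)v_{\lambda^\iota}$ for some scalars $t(\lambda)$. The previous paragraph gives $t(\lambda+\mu)=t(\lambda)t(\mu)$. After composing $c$ with a unique element of the torus, we have $t=1$. The conditions now imposed on $c$ determine it, and they are invariant under $W_F$. So $c$ commutes with the geometric action.

Return to kernels, and let $\theta$ be the automorphism of $\hH$ defined by $c\circ h=\theta(h)\circ c$. Some element of $W_F$ acts geometrically on $\hH$ as conjugation by $\rho(q^m)$ with $m\neq0$. Since $\theta$ commutes with it, $\theta$ fixes $2\rho$. Hence $\theta$ preserves $(\hB,\hT)$, and $c$ also commutes with the pinned action.

As $s$ sends $\lambda$ to $\lambda^\iota$, we have $\theta=\Ad(t)\circ\iota$ with $t\in(\hT_{\rm ad})^Q$. This last group is connected, because $Q$ permutes a basis of the root lattice. So $t$ lifts to $\hT^Q$. Correcting $c$ by such a lift gives $\theta=\iota$. This proves (1) and the stability of $\Ss$.

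The maps $c_{A^s}c_A$ form a tensor automorphism of $V$, hence an element $z\in\hH(\Lambda)$. By (1), it lies in $Z^Q$. It commutes with $c$, so $z=\iota(z)=z^{-1}$.

Any other tensor isomorphism inducing $\iota$ on $\hH$ has the form $c\zeta$ with $\zeta\in Z$, and its square is $\iota(\zeta)\zeta z=z$. Therefore $z$ depends only on the tensor category of kernels over $\Omega$ and its involution $s$. These do not change under a finite separable extension of $F$, which proves the last assertion.
\end{proof}

We fix $c$ and $z$ from now on. We will see in \S\ref{sign} that $z=e$.

\section{The double coset lemma}\label{DC}

\subsection{The period functor}
For any $S$, let $a:\Bun\times S\to S$ be the projection, and put
\[
\PP=a_\natural f^*:D(\Bun'\times S)\to D(S).
\]
This commutes with base change in $S$. For $S=*$, we regard $\PP$ as a functor on $\Cc$.

\begin{lemm}\label{per}
For a smooth $\Lambda$-representation $\pi$ of $H(E)$, there is a natural isomorphism $\Hom(\PP(i_\natural\pi),\Lambda)\simeq\Per(\pi)$.
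\end{lemm}

\begin{proof}
A bundle on $X_S$ is a bundle on $X'_S$ together with a descent datum. The descent data on the trivial bundle form the locally profinite set $\{g\in H(E):g\sigma(g)=1\}$. The orbits of $H(E)$ on this set are open. They are indexed by the finitely many $\alpha$, and have stabilizers $H_\alpha(F)$. So the preimage of $[*/H(E)]$ under $f$ is $\coprod_\alpha[*/H_\alpha(F)]$. The lemma follows by base change and adjunction.
\end{proof}

\subsection{Gluing}
Let $y:S\to\Div'$ have image $x$ in $\Div$. The preimage of $x$ in $X'_S$ is the disjoint union of $y$ and $\sigma y$. The completions of $X'_S$ along $y$ and along $\sigma y$ are both identified with the completion of $X_S$ along $x$.

Let $\Zz_n$ be the stack over $S$ of chains $\Ff_0\dar\cdots\dar\Ff_n$ of bundles on $X_S$, modified at $x$. For such a chain, let $[a,b]$ be the bundle on $X'_S$ obtained by gluing $f(\Ff_a)$ on the complement of $\sigma y$ to $f(\Ff_b)$ on the complement of $y$. Thus $[a,b]$ agrees with $\Ff_a$ near $y$ and with $\Ff_b$ near $\sigma y$, and $[a,a]=f(\Ff_a)$. We also regard $[a,b]$ as a map $\Zz_n\to\Bun'\times S$.

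\begin{lemm}\label{dcl}
\begin{enumerate}
\item The pair $(\Ff_1,\ [0,1]\dar[1,1])$ identifies $\Zz_1$ with the stack of pairs $(\Ff,\ \Ee\dar f(\Ff))$ with modification at $y$. The induced local modification is $\Ff_0\dar\Ff_1$.
\item The pair $(\Ff_0,\ [0,1]\dar[0,0])$ identifies $\Zz_1$ with the stack of such pairs with modification at $\sigma y$. The induced local modification is $\Ff_1\dar\Ff_0$.
\end{enumerate}
\end{lemm}

\begin{proof}
By Beauville--Laszlo gluing, modifying $f(\Ff_1)$ at $y$ amounts to modifying its completion along $y$. This is the completion of $\Ff_1$ along $x$, so it also amounts to modifying $\Ff_1$ at $x$. If $\Ff_0$ is the result on $X_S$, the result on $X'_S$ is $[0,1]$. This proves (1). Exchanging $y$ with $\sigma y$ and $\Ff_0$ with $\Ff_1$ gives (2).
\end{proof}

\begin{rema}
Locally at $x$, put $G=LH\times LH$ and $J=L^+H\times L^+H$, with $\sigma$ exchanging the factors. The lemma is the global form of the following statement: the first component of $\sigma(g)g^{-1}$ identifies $J\backslash G/G^\sigma$ with $L^+H\backslash LH/L^+H$, and turns $\sigma$ into inversion. This is our counterpart of \cite[Lemma 6.7]{Se}. No condition on $p$ appears, because the action of $\sigma$ on $J$ is induced.
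\end{rema}

By Lemma \ref{dcl}, base change and the projection formula, both $\PP T_{A,y}M$ and $\PP T_{A^s,\sigma y}M$ are the $\natural$-pushforward of $A_{01}\otimes[0,1]^*M$ from $\Zz_1$ to $S$. We obtain an isomorphism
\[
\beta_{A,y}:\PP T_{A,y}\simeq\PP T_{A^s,\sigma y}.
\]
It is natural in $A$ and commutes with base change in $S$. Its inverse is $\beta_{A^s,\sigma y}$. It is the identity when $A$ is supported on trivial modifications.

\subsection{Compatibility with convolution}

\begin{prop}\label{mult}
The isomorphism $\tau\circ\beta_{A*A',y}$ is equal to the composite
\begin{multline*}
\PP T_{A,y}T_{A',y}\xrightarrow{\beta_A}\PP T_{A^s,\sigma y}T_{A',y}\xrightarrow{\kappa}\PP T_{A',y}T_{A^s,\sigma y}\\
\xrightarrow{\beta_{A'}}\PP T_{A'^s,\sigma y}T_{A^s,\sigma y}\xrightarrow{\kappa}\PP T_{A^s,\sigma y}T_{A'^s,\sigma y}.
\end{multline*}
\end{prop}

\begin{proof}
Each of the first four functors is computed on a stack of two successive modifications ending at a bundle $f(\Ff)$. By gluing as in Lemma \ref{dcl}, each of these stacks is $\Zz_2$. The two modifications are, in the four cases:
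\[
\begin{array}{ll}
{\rm(i)}\ \ [0,2]\dar[1,2]\dar[2,2],\qquad&{\rm(ii)}\ \ [0,2]\dar[1,2]\dar[1,1],\\[2pt]
{\rm(iii)}\ \ [0,2]\dar[0,1]\dar[1,1],&{\rm(iv)}\ \ [0,2]\dar[0,1]\dar[0,0].
\end{array}
\]
Since $(A^s)_{ba}=A_{ab}$, each functor sends $M$ to the $\natural$-pushforward $N$ of $A_{12}\otimes A'_{01}\otimes[0,2]^*M$ from $\Zz_2$ to $S$.

The map $\beta_A$ replaces the last step of (i) by that of (ii), keeping the chain fixed. The first $\kappa$ performs the two disjoint modifications of (ii) in the other order, which gives (iii). The map $\beta_{A'}$ replaces the last step of (iii) by that of (iv). So each of the first three arrows is the identity of $N$.

Now compute $N$ by first pushing forward along the map $\Zz_2\to\Zz_1$ which forgets $\Ff_1$. Description (i) becomes $[0,2]\dar[2,2]$, with kernel $A*A'$. Description (iv) becomes $[0,2]\dar[0,0]$, with kernel $A'^s*A^s$. The identity of $N$ is therefore $r\circ\beta_{A*A',y}$. We conclude by \eqref{tau}.
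\end{proof}

\section{The universal parameter}\label{UP}

\subsection{Matrix entries}
The next lemma is the usual construction of the internal endomorphism algebra in a module category \cite[\S7.9]{EGNO}. All identities below are checked on one object at a time. So, to avoid questions of size, $\Cc$ may be replaced by any small full subcategory stable under the Hecke operators.

\begin{lemm}\label{B}
There is an associative $\Lambda$-algebra $B$ with an algebraic action of $\hH$, and there are identifications
\[
\Hom(\PP T_U,\PP T_{U'})=\bigl(B\otimes\Hom(U,U')\bigr)^{\hH}\qquad(U,U'\in\Rep(\hH)),
\]
with the following properties. Composition is matrix multiplication. Morphisms of $\Rep(\hH)$ give matrices with entries in $\Lambda$. For a morphism $u$, the matrix of $uT_{U''}$ is $u\otimes1$. In particular, $\End(\PP)=B^{\hH}$.
\end{lemm}

\begin{proof}
Put $B=\bigoplus_U\Hom(\PP T_U,\PP)\otimes U$, the sum being over irreducible $U$. By semisimplicity, $\Hom(\PP T_U,\PP)=\Hom_{\hH}(U,B)$ for all $U$. Given $b:\PP T_U\to\PP$ and $b':\PP T_{U'}\to\PP$, define $b'(v')b(v)$ to be the value of $b'\circ(bT_{U'})$ at $v\otimes v'$. This is an associative unital product.

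Duality in $\Rep(\hH)$ gives $\Hom(\PP T_U,\PP T_{U'})=\Hom(\PP T_{U\otimes U'^*},\PP)$, which is the required identification. Inserting the coevaluation of $U'$ turns composition into matrix multiplication. The other properties follow from the definition.
\end{proof}

\subsection{The action of $W_F$}
By full faithfulness of pullback to $\Omega$, the maps $\beta_{A,y_0}$ and $\beta_{A,\sigma y_0}$ give an isomorphism of functors on $\Cc$:
\[
\beta:\PP(T_A\oplus T'_A)\simeq\PP(T'_{A^s}\oplus T_{A^s})\qquad(A\in\Ss).
\]
It satisfies $\beta^2=1$. It is $W_F$-equivariant, since $\beta_{A,y}$ commutes with base change. For $w\in W_F$, define
\[
u_w(A)=
\begin{cases}
w:\PP T_A\to\PP T_A&\text{if }\eps(w)=0,\\
\beta\circ w:\PP T_A\to\PP T_{A^s}&\text{if }\eps(w)=1.
\end{cases}
\]
These maps are natural in $A\in\Ss$, and
\begin{equation}\label{hom}
u_w\circ u_{w'}=u_{ww'}.
\end{equation}
We regard them as matrices over $B$, and we use $\tau$ to identify $(A*A')^s$ with $A^s*A'^s$.

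\begin{lemm}\label{comm}
The entries of the matrices $u_w(A)$ generate a commutative subalgebra $B_0$ of $B$, and $u_w(A*A')=u_w(A)\otimes u_w(A')$.
\end{lemm}

\begin{proof}
We claim that
\begin{equation}\label{two}
u_w(A*A')=\kappa\circ(u_w(A')T)\circ\kappa\circ(u_w(A)T),
\end{equation}
where $T$ stands for the remaining Hecke operator and all legs are at $y_0$.

For $w\in W_E$, this follows from (H1) and (H2). For $w\notin W_E$, apply Proposition \ref{mult} at $y=\sigma y_0$. Together with (H1), it gives
\[
u_w(A*A')=\kappa\circ\beta_{A'}\circ\kappa\circ\beta_A\circ(1,w)\circ(w,1).
\]
By naturality, $\beta_A$ commutes with $(1,w)$. By (H2), $\kappa\circ(1,w)=(w,1)\circ\kappa$. This proves \eqref{two}.

We may assume that $A$ and $A'$ each have a single parity. The two maps $\kappa$ in \eqref{two} then differ from the flip of $\Rep(\hH)$ by the same sign. So \eqref{two} reads
\[
u_w(A*A')=(1\otimes u_w(A'))(u_w(A)\otimes1).
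\]
Now $u_w$ is natural for the commutativity constraint, and $s$ is symmetric. Exchanging $A$ and $A'$ therefore shows that the two factors can be written in the other order. Thus, for a fixed $w$, all entries commute.

Let $w\in W_E$. By (H2), the endomorphism $(1,w)$ of $\PP T_AT_{A'}$ has matrix $1\otimes u_w(A')$. By naturality, it is intertwined with $u_w(A')$ by $bT_{A'}$, for every $b:\PP T_A\to\PP$. The entries of such morphisms $b$ span $B$, since every representation of $\hH$ is a summand of the restriction of one of $\hH\rtimes Q$. So the entries of $u_w(A')$ are central in $B$. As $W_F$ is generated by $W_E$ and $j$, the lemma follows from \eqref{hom}.
\end{proof}

\begin{theo}\label{univ}
There is an algebra homomorphism $\Theta:\Aa_F^z\to\End(\PP)$ such that the composite $\Aa_E\to\End(\PP)$ is induced by the action of $\Aa_E$ on $\Cc$.
\end{theo}

\begin{proof}
Write $u_w=g_w\circ c^{\eps(w)}$. By Lemma \ref{comm}, $g_w$ is a tensor automorphism of the functor $V\otimes B_0$ on $\Ss$, hence a point of $(\hH\rtimes Q)(B_0)$. On representations of $Q$, the maps $\beta$ and $c$ are the identity and $u_w$ is the action of $w$. So $g_w=(h_w,w)$ with $h_w\in\hH(B_0)$.

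By \eqref{hom} and Proposition \ref{selfdual},
\[
h_{ww'}=z^{\eps(w)\eps(w')}\,h_w\cdot\iota^{\eps(w)}w(h_{w'}).
\]
In view of \eqref{law}, this says that $\Phi(w)=(h_w,w)$ defines a homomorphism $\Phi:W_F\to\Gg_z(B_0)$.

The matrices $u_w(A)$ are $\hH$-invariant. This means that the action of $\hH$ on $B_0$ changes $\Phi$ by conjugation in $\Gg_z$. So evaluation at $\Phi$ gives a homomorphism $\Theta:\Aa_F^z\to B_0^{\hH}\subseteq\End(\PP)$.

Finally, apply $\PP$ to \eqref{exc}. By (H2), the middle arrow has matrix $1\otimes\Phi(\gamma_1)\otimes\dots\otimes\Phi(\gamma_n)$. The composite is therefore the value of \eqref{fun} at $(\Phi(\gamma_1),\dots,\Phi(\gamma_n))$, as required.
\end{proof}

\begin{coro}\label{zext}
Let $\pi$ be an irreducible distinguished $R$-representation of $H(E)$. Then $\varphi_\pi$ extends to a semisimple parameter $W_F\to\Gg_z(R)$.
\end{coro}

\begin{proof}
Let $b$ lie in the kernel of $\Aa_E\to\Aa_F^z$. By Theorem \ref{univ} and Lemma \ref{per}, $b$ kills every $H(F)$-invariant linear form on every smooth $\Lambda$-representation. Apply this to evaluation at $1$ on the smoothly induced representation ${\rm Ind}_{H(F)}^{H(E)}\Lambda$. Since $b$ commutes with $H(E)$, it kills this representation.

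Let $U$ be an open pro-$p$-subgroup of $H(E)$. The element $b$ acts on $U$-fixed vectors through an element of $O[U\backslash H(E)/U]$. So it acts on functions on $H(F)\backslash H(E)/U$ by a matrix over $O$, with finitely many non-zero entries in each row. This matrix vanishes over $\Lambda$, so it is zero. Hence $b$ kills ${\rm Ind}_{H(F)}^{H(E)}R$, which contains $\pi$.

The character of $\Aa_E$ on $\pi$ thus factors through the image of $\Aa_E$ in $\Aa_F^z$. It extends to $\Aa_F^z$, because this ring is integral over that image and $R$ is algebraically closed. We conclude by Lemma \ref{finite}.
\end{proof}

\section{Statement of the final results}

\subsection{The sign}\label{sign}
We determine $z$ by applying Corollary \ref{zext} to a principal series.

\begin{prop}\label{ze}
We have $z=e$.
\end{prop}

\begin{proof}
By Proposition \ref{selfdual}, we may assume that $H$ is split and that $Q={\rm Gal}(E/F)$. Let $T$ be a split maximal torus of $H$, and $P$ a Borel subgroup containing it.

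Elements of $p$-power order are Zariski dense in $\hT(\Lambda)$. So we can choose $t_0\in\hT(\Lambda)$, of order $p^m$, whose centralizer is $\hT$. The group $E^\times/F^\times$ is isomorphic to the group of elements of norm $1$. Its pro-$p$ part is infinite and has finite torsion, so there is a continuous surjection $\nu:E^\times/F^\times\to\mathbf Z/p^m$.

View $\nu$ as a homomorphism on $W_E$, and put $\varphi(w)=t_0^{\nu(w)}$. By class field theory,
\[
\varphi(jwj^{-1})=\varphi(w)^{-1},\qquad\varphi(j^2)=1,
\]
and the character $\chi$ of $T(E)$ with parameter $\varphi$ is trivial on $T(F)$.

With our square roots, $\delta_{P(E)}^{1/2}$ restricts to $\delta_{P(F)}$. Integration over the closed orbit $P(F)\backslash H(F)$ is therefore a non-zero invariant linear form on the normalized induction of $\chi$. Some irreducible subquotient is then distinguished, and its parameter is $\varphi$. By Corollary \ref{zext} and \eqref{ext}, there is $h\in\hH(\Lambda)$ such that
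\[
h\,\iota(t_0)h^{-1}=t_0^{-1},\qquad z\,h\,\iota(h)=1.
\]

Let $n$ be the Tits representative of $w_0$. We have $\iota(n)=n$ and $n^2=e$ \cite[\S5]{AV}, and $\Ad(n)\circ\iota$ inverts $\hT$. The first relation gives $h=tn$ with $t\in\hT$. Hence $h\,\iota(h)=tt^{-1}n^2=e$, and the second relation gives $z=e$.
\end{proof}

\subsection{Base change}
Prasad's character $\omega_H$ \cite[\S8]{Pr} has parameter $w\mapsto e^{\eps(w)}$. It can be described as follows. By \cite[\S5.3]{BG}, there are a central extension $1\to\mathbf G_m\to H_1\to H\to1$ and a character $\xi$ of $H_1$ restricting to the square on $\mathbf G_m$, such that
\[
\widehat H_1=(\hH\times\mathbf G_m)/\langle(e,-1)\rangle.
\]
The second factor is the cocharacter $\widehat\xi$ dual to $\xi$, and $Q$ acts trivially on it. Let $\omega_{E/F}$ be the quadratic character of $F^\times$ attached to $E$. Then $\omega_{E/F}\circ\xi$ factors through the surjection $H_1(F)\to H(F)$, and it induces $\omega_H$.

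\begin{theo}\label{BC}
Let $\pi$ be an irreducible $R$-representation of $H(E)$.
\begin{enumerate}
\item If $\pi$ is distinguished, then $\varphi_\pi$ extends to a semisimple parameter $W_F\to\Gg_e(R)$.
\item If $\pi$ is $\omega_H$-distinguished, then $\varphi_\pi$ extends to a semisimple parameter $W_F\to{}^LH^{\rm op}(R)$.
\end{enumerate}
\end{theo}

\begin{proof}
Assertion (1) is Corollary \ref{zext} together with Proposition \ref{ze}.

For (2), choose a smooth $R$-character $\mu$ of $E^\times$ extending $\omega_{E/F}$. Let $\pi_1$ be the inflation of $\pi$ to $H_1(E)$, twisted by $\mu^{-1}\circ\xi$. It is distinguished. Its parameter is $\varphi_\pi\cdot(\widehat\xi\circ\nu)$, where $\nu$ is the character of $W_E$ attached to $\mu^{-1}$. We have $\nu(jwj^{-1})=\nu(w)^{-1}$ and $\nu(j^2)=-1$.

Apply (1) to $H_1$. We get an element $x=(h\,\widehat\xi(b),j)$ satisfying \eqref{ext} for $\varphi_{\pi_1}$, with $h\in\hH(R)$ and $b\in R^\times$. The cocharacter $\widehat\xi$ is central, fixed by $Q$ and inverted by $\iota$. So the first relation of \eqref{ext} says that $(h,j)$ conjugates $\varphi_\pi(w)$ to $\varphi_\pi(jwj^{-1})$. The second says that
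\[
\bigl(e\,h\cdot\iota j(h),\ j^2\bigr)=\widehat\xi(-1)\,\varphi_\pi(j^2)=e\,\varphi_\pi(j^2).
\]
Hence $(h,j)$, now viewed in $\Gg_1={}^LH^{\rm op}$, satisfies \eqref{ext} for $\varphi_\pi$. The resulting extension defines a character of $\Aa_F^1$, so Lemma \ref{finite} provides a semisimple extension.
\end{proof}

\begin{rema}
For $H=\GL_n$, the group $\Gg_e$ is the semidirect product of $\GL_n$ by the inverse transpose. Assertion (1) then says that $\varphi_\pi$ is conjugate-orthogonal, in agreement with the results recalled in the introduction.
\end{rema}

\subsection{The decomposition of periods}

\begin{theo}\label{DEC}
For a smooth $\Lambda$-representation $\pi$ of $H(E)$, the space $\Per(\pi)$ is an $\Aa_F^e$-module, functorially in $\pi$, on which $\Aa_E$ acts through the Bernstein centre. If $\pi$ is irreducible, $\Per(\pi)$ is the direct sum of the generalized eigenspaces $\Per(\pi,\psi)$ for $\psi\in\Fib(\varphi_\pi)$. For $\zeta\in Z^Q$, multiplication by the scalars $\langle\alpha,\zeta\rangle$ carries $\Per(\pi,\psi)$ onto $\Per(\pi,\zeta\psi)$.
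\end{theo}

\begin{proof}
The first assertion follows from Theorem \ref{univ}, Lemma \ref{per} and Proposition \ref{ze}.

If $\pi$ is irreducible, the action factors through $\Aa_F^e\otimes_{\Aa_E}\Lambda$, formed with the character of $\varphi_\pi$. By Lemma \ref{finite}, this ring is integral over $\Lambda$ and its spectrum is the finite set $\Fib(\varphi_\pi)$. It is thus a finite product of local rings, and its idempotents give the decomposition.

For the last assertion, recall that the Kottwitz invariant $\deg:|\Bun|\to X^*(Z^Q)$ is locally constant. A modification of type $\lambda$ changes it by $\pm\lambda$, for a fixed sign \cite[\S\S III.2--3]{FS}. Multiplication by the function $\Ff\mapsto\deg(\Ff)(\zeta)$ defines an automorphism $t$ of $\PP$, hence a unit of $B^{\hH}$. On $\Per(\pi)$, it acts by the scalars $\langle\alpha,\zeta\rangle$.

In the two descriptions of $\Zz_1$ given by Lemma \ref{dcl}, $t$ acts through $\deg(\Ff_1)$ and through $\deg(\Ff_0)$ respectively. So $t\beta_At^{-1}=\beta_A\circ\zeta^{\pm1}$, where $\zeta$ acts on $A$. Moreover, $t$ commutes with the action of $W_F$ on Hecke operators. Conjugating the entries of $\Phi$ by $t$ therefore gives the twist $\zeta^{\mp1}\Phi$. It follows that $t$ permutes the idempotents above as $\zeta$ permutes $\Fib(\varphi_\pi)$.
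\end{proof}

The only auxiliary choice in the construction is that of $c$. It is unique up to an element of $Z^Q$, and changing it relabels all the summands by the corresponding twist.

\begin{coro}\label{inner}
Suppose that $F$ does not have characteristic $2$. Let $\pi$ be an irreducible $\Lambda$-representation of $H(E)$, and let $\zeta\in Z^Q$ have no fixed point in $\Fib(\varphi_\pi)$. Then
\[
\sum_\alpha\langle\alpha,\zeta\rangle\dim\Hom_{H_\alpha(F)}(\pi,1)=0.
\]
\end{coro}

\begin{proof}
The space $\Per(\pi)$ has finite dimension by \cite{De}. The sum is the trace of an operator which permutes the summands $\Per(\pi,\psi)$ and fixes none of their indices.
\end{proof}

\end{document}
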